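\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newenvironment{stmt}[1]{\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newenvironment{rmk}{\par\medskip\noindent\textit{Remark.}\ }{\par\medskip}

\title{The Hu--Keel quotient theorem without projectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

In this note we determine which pairs of compact complex manifolds are quotients of a single projective manifold:

\begin{stmt}{1.0 Theorem}
For compact connected complex manifolds $X$ and $Y$ the following are equivalent.
\begin{enumerate}
\item $X$ and $Y$ are Moishezon and bimeromorphic.
\item There are a connected projective manifold $Z$, an algebraic action of a reductive group $G$ on $Z$, and two $G$-stable Zariski open subsets on which $G$ acts freely and properly, with quotients $X$ and $Y$.
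\end{enumerate}
\end{stmt}

Hu and Keel \cite[1.1]{HK} obtained (2), with $G=\mathbb C^*$, for a birational morphism between \emph{projective} manifolds. Our main result keeps $Z$ projective, but does not require $X$ and $Y$ to be projective, complete, or even schemes:

\begin{stmt}{1.1 Theorem}
Let $f:X\dashrightarrow Y$ be a birational map between smooth, irreducible, separated algebraic spaces of finite type over a field. Then for some $N$ there are a normal projective variety $Z$ with an action of $G=\GL_N\times\Gm$, and $G$-stable open subsets $Z_1,Z_2\subset Z$, such that $Z_1/G=X$, $Z_2/G=Y$, and $Z_1\cap Z_2$ induces $f$. More precisely:
\begin{enumerate}
\item $Z_1\to X$ and $Z_2\to Y$ are principal $G$-bundles.
\item $Z_1$ and $Z_2$ lie in a $G$-stable quasi-affine open subset of $Z$ which is a principal $\GL_N$-bundle over a smooth separated algebraic space $B$.
\end{enumerate}
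In characteristic zero $Z$ can be taken smooth. If in addition $f$ is a projective morphism, we can also arrange that
\begin{enumerate}
\item[(3)] $B$ is projective over $Y$, and the sets $Z_i/\GL_N\subset B$ are the semi-stable loci, relative to $Y$, of two $\Gm$-linearizations of one relatively ample line bundle. These differ by a character.
\end{enumerate}
\end{stmt}

When $Y$ is projective, so is the space $B$ in (3), and the choice $Z=B$ is the smooth case of \cite[1.1]{HK}. In general the two changes in the conclusion are forced. The $Z_i$ cannot be semi-stable loci of ample line bundles on $Z$, since the quotients would then be projective. The group cannot be a torus, since $Z_i$ would then be covered by stable affine open sets \cite{Su}, and the quotients would be schemes. Hironaka's examples show that a smooth proper algebraic space of dimension three need not be a scheme.

(1.0) follows from (1.1) and Artin's equivalence between Moishezon spaces and proper algebraic spaces over $\mathbb C$ \cite[7.3]{Ar}. For the converse implication, the quotient of a variety by a free proper action is an algebraic space, and the two quotients share a dense open set.

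Theorem (1.1) has content already for $X=Y$:

\begin{stmt}{1.2 Corollary}
Every smooth separated algebraic space of finite type over a field has the resolution property: each coherent sheaf on it is a quotient of a vector bundle.
\end{stmt}

Indeed, each connected component is a free quotient of a smooth quasi-affine variety by a reductive group, and such quotients have the resolution property by Thomason \cite{Th}; see also \cite[2.1]{To}. This answers, for smooth separated algebraic spaces, Totaro's question whether every stack with affine diagonal has the resolution property. As far as I know this case was open from dimension three on. Mathur and Schr\"oer \cite{MS} prove the property outside codimension three, allowing singularities.

The earlier extensions of \cite[1.1]{HK} that I know are of two kinds. Hu's theorem on finite quotient singularities \cite{Hu}, and the geometric realizations of \cite{ORSW} and \cite{BRSU}, have $Z$ projective but assume that $X$ and $Y$ are projective. The cobordisms of W{\l}odarczyk \cite{Wl}, of \cite{AKMW} and of \cite{AT} allow more general $X$ and $Y$, but are then not projective over the field. Lemmas 1 and 2 below are versions of these cobordisms. The factorization of $f$ obtained from (1.1.3) by crossing walls is therefore not new. The new point is that it takes place among quotients of one projective manifold.

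The proof shows that a bundle of jets of coordinate systems is quasi-affine (2.2). These bundles come from the formal geometry of Gelfand and Kazhdan, and jets were used in \cite{EHKV} to remove stabilizers from stacks. We use them to turn an algebraic space into a scheme. The torus bundle in (2.1) is the usual Cox construction, which suffices for schemes \cite{Ha}, and the change of group there is as in \cite{To}. The main step, Lemma 4, is a Newton iteration in the manner of Tougeron and Elkik, controlled by Huneke's uniform Artin--Rees theorem.

We work over a field $k$. A \emph{space} is a separated algebraic space of finite type over $k$. We use three standard facts about a smooth space. It has a dense affine open subscheme. The complement of such a subscheme is a divisor, because the inclusion is an affine morphism. And it is a scheme near each point of codimension one \cite[Tag 0ADD]{St}. For a function $g$ on $W$ we write $W_g$ for the open set $g\ne0$.

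\begin{proof}[Proof of (1.1)]
We first construct $B$, and then pass from $B$ to $Z$ by (2.1) below. Choose a dense affine open $U\subset X$ on which $f$ is an open immersion, and regard it also as a subset of $Y$.

\begin{stmt}{Lemma 1}
There is a smooth $\Gm$-space $B$ with $U\times\Gm$ as a dense stable open subset, and with stable open subsets $B_1,B_2$ which are principal $\Gm$-bundles over $X$ and $Y$ extending $U\times\Gm\to U$.
\end{stmt}

\begin{proof}
Let $D=X\setminus U$, and let $B_1\to X$ be the bundle of trivializations of $\cO(D)$. The canonical section of $\cO(D)$ gives a function $t$ on $B_1$. It vanishes exactly over $D$ and identifies $(B_1)_t$ with $U\times\Gm$. Glue $B_1$ to $B_2=Y\times\Gm$ along this open set.

To see that the result is separated, we check that the diagonal copy of $U\times\Gm$ is closed in $B_1\times B_2$. On its closure $t$ equals the $\Gm$-coordinate of $B_2$, and so is invertible. Thus the closure lies in $(U\times\Gm)\times B_2$. There the diagonal is the graph of a morphism to a separated space, hence closed.
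\end{proof}

\begin{stmt}{Lemma 2}
Suppose $k$ has characteristic zero and $f$ is a projective morphism. Then, after shrinking $U$, we can take $B$ in Lemma 1 projective over $Y$, with $B_1$ and $B_2$ semi-stable loci as in (1.1.3).
\end{stmt}

\begin{proof}
The direct image of a high power of an $f$-ample line bundle is torsion free of rank one. As $Y$ is smooth, it is an ideal $I$ tensored with a line bundle, and $X$ is the blowup of $I$. Shrink $U$ so that $I|_U=\cO_U$.

Let $B'$ be the relative Proj of the subalgebra of $\cO_Y[t,w]$, graded by $w$, generated by
$$(I\oplus\cO_Yt\oplus\cO_Yt^2)\,w .$$
Let $\Gm$ act with weight one on $t$. For a rational number $\lambda\ne0,1,2$, linearize $\cO(1)$ by subtracting $\lambda$ from the weights. A point is then semi-stable exactly when some generator of weight $<\lambda$ and some generator of weight $>\lambda$ are nonzero there.

For a nonzero local section $u$ of $I$, the chart $uw\neq0$ has ring $\cO_Y[I/u][t/u]$. Its semi-stable points for $\lambda=1/2$ are those with $t/u\ne0$. So this semi-stable locus $B_1$ is a principal $\Gm$-bundle over $X$. The chart $t^2w\ne0$ has ring $\cO_Y[1/t]$. So the semi-stable locus for $\lambda=3/2$ is $B_2=Y\times\Gm$.

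Let $\mu:B\to B'$ be the functorial resolution \cite[3.36, 3.9.1]{Ko}. It commutes with smooth morphisms, so it applies to spaces and is a composite of blowups with stable centers. It is an isomorphism over the smooth set $B_1\cup B_2$. Choose a linearized $\mu$-ample line bundle $A$. For $a\gg0$ the bundle $L=\mu^*\cO(2a)\otimes A$ is ample over $Y$.

Twist $L$ by the characters which subtract $a$ and $3a$ from the weights. By the Hilbert--Mumford criterion, stability of a point depends only on the signs of the weights at the two limits of its orbit. The weights of $A$ at fixed points are bounded, while those of the twists of $\mu^*\cO(2a)$ have absolute value at least $a$. So for $a\gg0$ the two semi-stable loci are $\mu^{-1}(B_1)$ and $\mu^{-1}(B_2)$.
\end{proof}

In either case $B$ has the stable dense affine open subset $U\times\Gm$. By (2.1) there is a $\Gm$-equivariant principal $\GL_N$-bundle $Q\to B$ with $Q$ quasi-affine. Let $Z_i\subset Q$ be the preimage of $B_i$.

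The ring $H^0(Q,\cO)$ is a union of finite dimensional representations of $G$. So $Q$ is equivariantly isomorphic to a locally closed subvariety of a representation $E$. Let $Z$ be the normalization of its closure in $\mathbb P(E\oplus k)$. Then $G$ acts on $Z$, and $Q$, being smooth, is open in $Z$. In characteristic zero replace $Z$ by its functorial resolution, which is projective, $G$-equivariant, and an isomorphism over $Q$.
\end{proof}

\begin{rmk}
The proof also applies to complex spaces $X,Y$ of dimension $d$ with finite quotient singularities, the projective case being that of \cite{Hu}. They are the coarse spaces of smooth separated Deligne--Mumford stacks with trivial generic stabilizer \cite[2.8]{Vi}. The stabilizers act faithfully on tangent spaces, so the bundles of tangent frames are smooth $\GL_d$-spaces. They share a stable dense affine open set, the frame bundle of a common smooth affine open subset of $X$ and $Y$. Apply the construction of Lemma 1 to them, and then (2.1) with $\Gamma=\GL_d\times\Gm$. This exhibits $X$ and $Y$ as geometric quotients, with finite stabilizers, of open subsets of one projective manifold under $\GL_N\times\GL_d\times\Gm$.

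I do not know whether (1.1) holds for all normal $\mathbb Q$-factorial spaces. As in \cite{HK}, smoothness of $Z$ is not proved in positive characteristic.
\end{rmk}

\begin{stmt}{2.1 Proposition}
Let a smooth connected affine group $\Gamma$ act on a smooth irreducible space $B$, and suppose $B$ has a stable dense affine open subset. Then there is a $\Gamma$-equivariant principal $\GL_N$-bundle $Q\to B$ with $Q$ a quasi-affine scheme.
\end{stmt}

The proof uses the following bundles. Let $W$ be a smooth space of pure dimension $n$, let $z=(z_1,\dots,z_n)$, and let $r\ge1$. An \emph{$r$-frame} over a $k$-algebra $S$ is a morphism
$$\varphi:\Spec S[z]/(z)^{r+1}\to W$$
whose differential along $z=0$ is invertible. Its \emph{base point} is $\varphi(0)\in W(S)$. The $r$-frames form a space $P_r(W)$. The base point map $P_r(W)\to W$ is a principal bundle under the smooth connected affine group $G_r$ of $r$-jets of coordinate changes fixing the origin. In particular it is an affine morphism. Any group action on $W$ lifts to $P_r(W)$ and commutes with $G_r$.

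\begin{proof}[Proof of (2.1)]
Let $D_1,\dots,D_l$ be the components of the complement of the given affine open set. They are $\Gamma$-stable Cartier divisors. Let $W\to B$ be the bundle of trivializations of all the $\cO(D_j)$. It is a $\Gamma$-equivariant principal bundle under $T=\Gm^l$. The preimage $E_j$ of $D_j$ is a prime divisor, and is the divisor of a function $h_j$. Put $h=\prod h_j$ and $R=H^0(W,\cO)$. Then $W_h$ is affine, with ring $R[1/h]$.

If $u\in R[1/h]$ is nonzero, then $u\prod_j h_j^{-\operatorname{ord}_{E_j}u}$ lies in $R$ by normality, and has order zero along every $E_j$. So each nonzero rational function on $W$ is a Laurent monomial in the $h_j$ times a quotient of two elements of $R$ having order zero along every $E_j$. It follows that the local ring of $W$ at the generic point of $E_j$ is a localization of $R$.

These $l$ local rings are essentially of finite type over $k$. Hence they are all localizations of one finitely generated subalgebra $R_0\subset R$. We may assume that $h\in R_0$ and $R_0[1/h]=R[1/h]$. Then $W\to\Spec R_0$ is an open immersion on $W_h$ and is \'etale at every point of codimension one. By (2.2) below, $P=P_r(W)$ is quasi-affine for some $r$. It is a $\Gamma$-equivariant principal bundle over $B$ under $H=G_r\times T$.

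It remains to change the group. Embed $H$ in $\GL_m$. By Chevalley's theorem $H$ is the scheme-theoretic stabilizer of a line $kv$ in some representation of $\GL_m$. If $H$ acts on $v$ by the character $\chi$, then $(\mathrm{id},\chi^{-1})$ identifies $H$ with the stabilizer of $v$ in $\GL_m\times\Gm$. So $(\GL_m\times\Gm)/H$ is quasi-affine. Put $N=m+1$. Since $\GL_N/(\GL_m\times\Gm)$ is affine, $\GL_N/H$ is quasi-affine.

Now let $Q=\GL_N\times^HP$. The map $Q\to\GL_N/H$ is a quasi-affine morphism, because its pullback to $\GL_N$ is the projection from $\GL_N\times P$. Thus $Q$ is a quasi-affine scheme.
\end{proof}

\begin{stmt}{2.2 Theorem}
Let $W$ be a smooth space of pure dimension, and let $\pi:W\to V$ be a morphism to an affine scheme of finite type over $k$. Suppose that $\pi$ is an open immersion on a dense open subset, and is \'etale outside a closed subset of codimension at least two. Then $P_r(W)$ is a quasi-affine scheme for all $r\gg0$.
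\end{stmt}

\begin{proof}
The hypotheses are preserved by field extension and the conclusion descends, so we assume $k$ algebraically closed. Write $P_r=P_r(W)$ and $n=\dim W$. Embed $V$ in $\mathbb A^s$, with ideal generated by $F=(F_1,\dots,F_q)$. Let $J_r$ be the affine space of $s$-tuples of polynomials in $z$ of degree at most $r$. Taylor expansion gives a morphism
$$\tau_r:P_r\to J_r,\qquad \varphi\mapsto\pi\circ\varphi .$$
We show that for large $r$ the base point of $\varphi$ is determined by $\tau_r(\varphi)$, and then that it depends continuously on $\tau_r(\varphi)$.

\begin{stmt}{Lemma 3}
There is an $M\ge1$ such that any two $M$-frames over a field with the same image under $\tau_M$ have the same base point.
\end{stmt}

\begin{proof}
Let $\Spec S$ be an affine \'etale cover of the complement of the diagonal in $W\times W$. The space $P_r\times_{J_r}P_r$ is affine over $W\times W$. Let $\Spec S_r$ be its pullback to $\Spec S$. If the lemma fails, every $S_r$ is nonzero. Then $\varinjlim S_r$ is nonzero, and so maps to an algebraically closed field $K$.

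This gives two compatible sequences of frames over $K$, with equal images under every $\tau_r$ and with different base points. Lifting them to an affine \'etale chart of $W$ and passing to the limit, we get two flat morphisms $\varphi,\varphi':\Spec K[[z]]\to W$ with $\pi\varphi=\pi\varphi'$. By flatness both send the generic point into the dense open set on which $\pi$ is an immersion. So they agree at the generic point. As $W$ is separated they are equal, a contradiction.
\end{proof}

Fix $y\in W(k)$ and an isomorphism of the complete local ring of $W$ at $y$ with $k[[z]]$. This gives frames $p_r\in P_r(k)$ based at $y$.

\begin{stmt}{Lemma 4}
There are integers $r\ge M$ and $e\geq1$ with the following property. Let $\varphi$ be an $r$-frame over $k((\ep))$ such that $\tau_r(\varphi)$ has coefficients in $k[[\ep]]$ and reduces to $\tau_r(p_r)$ modulo $\ep$. Then, after the substitution $\ep\mapsto\ep^e$, the base point of $\varphi$ extends to a $k[[\ep]]$-point of $W$ with closed point $y$.
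\end{stmt}

\begin{proof}
The differential of $\pi$ and the Jacobian matrix of $F$ give a complex
\begin{equation}\tag{2.3}
0\to T_W\xrightarrow{\ \alpha\ }\cO_W^s\xrightarrow{\ \beta\ }\cO_W^q .
\end{equation}
It is exact where $\pi$ is \'etale. So $\alpha$ is injective, and a local section of $\ker\beta$ comes from a unique vector field defined outside codimension two. That vector field extends, since $W$ is smooth. Hence (2.3) is exact everywhere.

Put $\Lambda=k[[\ep,z]]$, with maximal ideal $\fm$, and pull (2.3) back along the flat map $\Spec\Lambda\to\Spec k[[z]]\to W$. Then $\pi$ becomes a vector of power series $\pi(z)$ with $F(\pi(z))=0$. The matrix $\alpha$ is $\partial\pi/\partial z$, and $\beta$ is the Jacobian matrix of $F$ evaluated at $\pi(z)$. We say that a vector lies in an ideal if all its entries do.

We use Huneke's uniform Artin--Rees theorem \cite[4.12]{Hun} in the following form. For finite modules $E'\subset E$ over a noetherian local ring there is an integer $c\geq0$ such that $\fa^mE\cap E'\subset\fa^{m-c}E'$ for \emph{every} ideal $\fa$ and every $m\ge c$. Apply it to the images of $\alpha$ and $\beta$. By exactness of (2.3) we get one $c$ such that, for every ideal $\fa\subset\Lambda$ and every $m\ge c$,
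\begin{align}
\beta\delta\in\fa^m&\ \Longrightarrow\ \delta\in\alpha\Lambda^n+\fa^{m-c}\Lambda^s,\tag{2.4}\\
\alpha\xi\in\fa^m&\ \Longrightarrow\ \xi\in\fa^{m-c}.\tag{2.5}
\end{align}
Call $\psi\in\Lambda^n$ \emph{admissible} if $\psi-z\in\fm^2$. The substitution $z\mapsto\psi$ is then an automorphism of $\Lambda$. Since (2.4) and (2.5) hold for all ideals, they hold with the same $c$ for the substituted matrices $\alpha(\psi)$ and $\beta(\psi)$.

Set
$$e=M+2c+1,\qquad r=2e+c .$$
Given $\varphi$ as in the statement, substitute $\ep^e$ for $\ep$, and let $\Phi\in k[[\ep]][z]^s$ be the resulting polynomial $\tau_r(\varphi)$. Then
\begin{equation}\tag{2.6}
F(\Phi)\in(z)^{r+1},\qquad \Phi-\pi(z)\in(\ep^e)+(z)^{r+1}\subset\fm^e .
\end{equation}
For $a\ge1$ put $\fa_a=(\ep^a,z_1,\dots,z_n)$.

\emph{Claim.} Let $\fa=\fa_a$ and $e\le m<2e$. Suppose $\psi$ is admissible and $\delta=\Phi-\pi(\psi)$ lies in $\fa^m$. Then there is a $\xi\in\fa^{M+1}$ with $\Phi-\pi(\psi+\xi)\in\fa^{m+1}$.

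Indeed $F(\pi(\psi))=0$, so Taylor's formula gives $F(\Phi)-\beta(\psi)\delta\in\fa^{2m}$. By (2.6),
$$\beta(\psi)\delta\in\fa^{2m}+(z)^{r+1}\subset\fa^{m+1+c}.$$
By (2.4) there is a $\xi$ with $\delta-\alpha(\psi)\xi\in\fa^{m+1}$. Then $\alpha(\psi)\xi\in\fa^m$, so $\xi\in\fa^{m-c}\subset\fa^{M+1}$ by (2.5). Taylor's formula again gives
$$\pi(\psi+\xi)-\pi(\psi)-\alpha(\psi)\xi\in\fa^{2m-2c}\subset\fa^{m+1}.$$
This proves the claim. Note that $\psi+\xi$ is again admissible.

By (2.6) we may start with $\psi=z$, $a=1$ and $m=e$. After $e$ applications of the claim the error lies in $\fa_a^{2e}$, which is contained in $\fa_{2a}^e$. So we may replace $a$ by $2a$ and repeat, indefinitely. The corrections and errors at stage $a$ lie in
$$\fa_a^{M+1}\subset(\ep^a)+(z)^{M+1}.$$
Therefore the successive $\psi$ converge $\ep$-adically modulo $(z)^{M+1}$. The limit $\psi_\infty$ satisfies
$$\psi_\infty\equiv z \bmod\fm^2,\qquad \pi(\psi_\infty)\equiv\Phi\bmod(z)^{M+1}.$$

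By the first congruence, the composite
$$\Spec\Lambda/(z)^{M+1}\xrightarrow{\ \psi_\infty\ }\Spec k[[z]]\to W$$
is an $M$-frame over $k[[\ep]]$ whose base point reduces to $y$. By the second, over $k((\ep))$ it has the same image under $\tau_M$ as the truncation of $\varphi$. By Lemma 3 the two frames have the same base point.
\end{proof}

We now finish the proof of (2.2). Embed $W$ as an open subspace of a proper space $\overline W$, by Nagata compactification \cite{CLO}. With $r$ as in Lemma 4, let $C\subset J_r\times\overline W$ be the reduced closure of the image of
$$P_r\to J_r\times W,\qquad\varphi\mapsto(\tau_r(\varphi),\varphi(0)).$$
Then $C$ is proper over $J_r$.

Put $j=\tau_r(p_r)$, and let $(j,y')$ be a closed point of $C$. The image of $P_r$ is constructible and dense in $C$. So, by taking a curve in an \'etale chart of $C$ and lifting it after a finite cover, we see that $(j,y')$ is the limit of the image of some $k((\ep))$-point of $P_r$. Lemma 4 and the separatedness of $\overline W$ give $y'=y$. Thus the fibre of $C$ over $j$ is the single point $(j,y)$.

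Consider the locus in $C$ where $C\to J_r$ is not quasi-finite, together with $C\setminus(J_r\times W)$. This is a closed set, and by properness its image in $J_r$ is closed. The image misses $j$. Choose a polynomial $g$ on $J_r$ which vanishes on it and has $g(j)\ne0$. Then $C_g$ is contained in $J_r\times W$. It is also finite over $(J_r)_g$, and so is an affine scheme. The morphism $P_r\to J_r\times W$ is affine, because $P_r\to W$ is. Hence $(P_r)_g$ is affine over $C_g$. So $(P_r)_g$ is an affine scheme containing $p_r$.

Finally let $y$ and $r$ vary. Consider the union of all the affine open subsets of $P_r$ of the form $(P_r)_g$, with $g\in H^0(P_r,\cO)$. It is stable under $G_r(k)$, so it is the preimage of an open set $W_r\subset W$. Since $P_{r+1}\to P_r$ is affine, $W_r\subset W_{r+1}$. We have shown that every closed point of $W$ lies in some $W_r$. As $W$ is noetherian, $W_r=W$ for $r\gg0$. For such $r$ the space $P_r$ is covered by finitely many affine open sets $(P_r)_g$, and so is a quasi-affine scheme.
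\end{proof}

\end{document}
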